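\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}

\title[Stable rings for the AB NLS]
{Stable Failure of Soliton Resolution\\ for the Equivariant Aharonov--Bohm NLS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider $i\partial_tu=H_\alpha u-|u|^pu$ on $\R^2$, where $H_\alpha$ is the Aharonov--Bohm Hamiltonian and zero flux is allowed. For $9/7\le p<4/3$ we prove that, in every angular channel, soliton resolution fails on a nonempty \emph{open} set of localized data. In particular it is false for generic radial data of the ordinary focusing NLS, in the sense that the data for which it holds are not dense. The solutions decay exactly like $t^{-2/(4-p)}$, while a fixed part of their mass stays in a ring of radius comparable to $t$ and width $t^{p/(4-p)}$. Rings with the profile of the one dimensional soliton are orbitally stable.

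The proof is nonperturbative. It rests on an almost monotone rescaled energy, obtained from a virial identity whose centers solve a clustering problem, and on a regularity estimate which prevents concentration at the pole. For $1\le p<9/7$, which includes the quadratic equation, the result is conditional on a bound near the pole.
\end{abstract}
\maketitle

\section{Introduction}

Let $H_\alpha$ denote the Friedrichs realization in $L^2(\R^2)$ of
\[
 (-i\nabla+A_\alpha)^2,\qquad A_\alpha(x)=\alpha\frac{(-x_2,x_1)}{|x|^2},\qquad \alpha\in\R,
\]
so that $H_0=-\Delta$. Our subject is the long time behavior of the focusing equation
\begin{equation}\label{eq:NLS}
 i\partial_tu=H_\alpha u-|u|^pu,\qquad 1\le p<2 .
\end{equation}
It is globally well posed in $L^2$ by the usual Strichartz argument; see \cite[Proposition 2.3]{DO}, whose proof adapts to all these powers.

For $p=1$, D'Ancona and Ozawa \cite{DO} constructed solutions asymptotic to
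\begin{equation}\label{eq:radiation}
 t^{-1}e^{i\vartheta(t,x)}\phi(x/t),\qquad \phi\in L^2,
\end{equation}
with an explicit real phase $\vartheta$. Free waves also have this asymptotic form. The question behind any construction of wave operators is whether the states it produces are the only ones. For the defocusing sign and $1<p<2$, localized solutions of finite energy do all behave like free waves \cite{TY,FGLV}. For the focusing sign one has to add solitary waves. The soliton resolution conjecture predicts that nothing else is needed, at least for generic data \cite{Sof,Tao,Cha}. We show that in every angular channel there is a third type of asymptotic state, and that it occurs for an open set of data.

Fix $m\in\mathbb Z$ and put $\mu=|m+\alpha|$. Equation \eqref{eq:NLS} preserves the channel of functions $e^{im\theta}f(r)$, on which $H_\alpha$ acts as the Friedrichs realization of
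\[
 L=-\partial_r^2-\frac1r\partial_r+\frac{\mu^2}{r^2}.
\]
We write $\|\cdot\|$ for the norm of $L^2((0,\infty),r\,dr)$, $\|\cdot\|_W$ for its restriction to an interval $W$, and $\nabla_\mu f=(f_r,\mu f/r)$. The space of data is
\[
 X_m=\{u=e^{im\theta}f(r):\ u\in\dom(H_\alpha),\ |x|^2u\in L^2\}
\]
with its natural norm. When $\alpha=m=0$, it consists of the radial $u\in H^2$ with $|x|^2u\in L^2$. For $t>0$ we define the \emph{profile} $v$ of $u$ by
\begin{equation}\label{eq:profile}
 u(t,x)=\frac1t\,e^{i|x|^2/(4t)}e^{im\theta}\,\overline{v(s,|x|/t)},\qquad s=\frac1t,
\end{equation}
and we set
\begin{equation}\label{eq:E}
 a=\frac p{4-p},\qquad \Lambda(s)=s^{a-1},\qquad
 E(s)=\frac12\|\nabla_\mu v(s)\|^2-\frac{s^{p-2}}{p+2}\int_0^\infty|v(s)|^{p+2}r\,dr .
\end{equation}

\begin{definition}[Ring forming data]\label{def:O}
Let $A,t_0\ge1$, $s_0=1/t_0$ and $\Lambda_0=\Lambda(s_0)$. The set $\mathcal O(A,t_0)$ consists of the states $u(t_0)\in X_m$ whose profile $v_0=v(s_0)$ satisfies
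\begin{equation}\label{eq:O}
 \|v_0\|<A,\qquad \|Lv_0\|<A\Lambda_0^2,\qquad
 \|\nabla_\mu v_0\|_{(0,1)}<A,\qquad E(s_0)<-\Lambda_0^2/A .
\end{equation}
\end{definition}

This set is open in $X_m$ (Section~\ref{sec:pc}). To see that it is not empty, take any $F\in C_c^\infty(\R)$ with
\[
 \mathcal E(F):=\frac12\int_\R|F'|^2-\frac1{p+2}\int_\R|F|^{p+2}<0
\]
and any $f$ with $e^{im\theta}f\in X_m$, and put
\begin{equation}\label{eq:example}
 v_0(r)=f(r)+\Lambda_0^{1/2}F\bigl(\Lambda_0(r-2)\bigr).
\end{equation}
Then $\Lambda_0^{-2}E(s_0)\to2\mathcal E(F)$ as $t_0\to\infty$. Hence \eqref{eq:O} holds for some $A$ and all large $t_0$. The mass of $F$ may be arbitrarily small and the background $f$ arbitrarily large.

\subsection{Main results}

The first result describes every solution starting in $\mathcal O(A,t_0)$.

\begin{theorem}[Stable rings]\label{the:main}
Let $9/7\le p<4/3$, $\alpha\in\R$, $m\in\mathbb Z$ and $A\ge1$. There are $T,C\geq1$, depending only on $A,p,\mu$, with the following property. If $t_0\ge T$ and $u$ solves \eqref{eq:NLS} with $u(t_0)\in\mathcal O(A,t_0)$, then:
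\begin{enumerate}
\item[(i)] for all $t\ge t_0$,
\[
 C^{-1}t^{-2/(4-p)}\le\|u(t)\|_\infty\le Ct^{-2/(4-p)};
\]
\item[(ii)] for all $t\ge t_0$ there is $R(t)\in[t/2,Ct]$ such that
\[
 \int_{R(t)\le|x|\le R(t)+t^a}|u(t,x)|^2dx\ge C^{-1};
\]
\item[(iii)] as $t\to\infty$, the velocity distributions $t^2|u(t,ty)|^2dy$ converge weakly to a rotation invariant measure, which gives mass at least $C^{-1}$ to a circle $|y|=c$ with $1/2\le c\le C$.
\end{enumerate}
\end{theorem}

In velocity space, radiation has an absolutely continuous distribution and a soliton is a point mass. A uniform measure on a circle is neither. The next statement makes this precise, for any choice of phase corrections and soliton profiles.

\begin{corollary}[Failure of soliton resolution on an open set]\label{cor:failure}
Let $9/7\le p<4/3$, $\alpha\in\R$ and $m\in\mathbb Z$. There is a nonempty open set $\mathcal U\subset X_m$ such that every solution with $u(0)\in\mathcal U$ satisfies, for some $c_0>0$,
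\begin{equation}\label{eq:failure}
 \liminf_{t\to\infty}\Bigl\|u(t)-t^{-1}e^{i\vartheta_0(t,x)}\phi(x/t)
 -\sum_{j=1}^Je^{i\vartheta_j(t,x)}\varphi_j\bigl(x-x_j(t)\bigr)\Bigr\|_{L^2(\R^2)}\ge c_0
\end{equation}
for all $J\ge0$, all $\phi,\varphi_j\in L^2(\R^2)$, all paths $x_j$ and all real phases $\vartheta_j$. The set $\mathcal U$ contains elements of $C_c^\infty(\R^2\setminus\{0\})$ of every positive mass, and elements with $\|u\|_2+\|H_\alpha^{1/2}u\|_2+\|u\|_\infty$ as small as we please.
\end{corollary}

The data in Theorem~\ref{the:main} need not be close to any special solution. If they are close to a soliton of the one dimensional equation wrapped around a circle, the solution keeps that shape forever.

\begin{theorem}[Orbital stability]\label{the:orbital}
Let $9/7\le p<4/3$, let $\omega_0>0$, and let $Q\in H^1(\R)$ be the positive even solution of $Q''-\omega_0Q+Q^{p+1}=0$. For every $\eta>0$ and every sufficiently large $t_0$, there is a nonempty open set of data $u(t_0)\in X_m$ whose solutions satisfy
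\begin{equation}\label{eq:orbital}
 \Bigl\|u(t)-e^{i(m\theta+|x|^2/(4t)+\gamma(t))}\,t^{-2/(4-p)}\,
 Q\Bigl(\frac{|x|-R(t)}{t^a}\Bigr)\Bigr\|_{L^2(\R^2)}\le\eta\qquad(t\ge t_0)
\end{equation}
with suitable real $\gamma(t)$ and $R(t)$, where $|R(t)/t-2|\le\eta$.
\end{theorem}

The open set is given explicitly in Section~\ref{sec:orbital}. The lower bound on $p$ enters only in the control of the solution near the pole. Without it we obtain the following conditional statement.

\begin{theorem}[Down to the quadratic power]\label{the:conditional}
Let $1\le p<4/3$. Theorem~\ref{the:main} holds for all those solutions which satisfy in addition
\begin{equation}\label{eq:pole-u}
 |u(t,x)|^p\le t^{-a-1/2}\qquad\text{for }t\ge t_0,\ |x|\le t/2 .
\end{equation}
\end{theorem}

For the quadratic equation, \eqref{eq:pole-u} reads $|u|\le t^{-5/6}$, which for large times is weaker than the linear rate $t^{-1}$. The ring then has width $t^{1/3}$ and height $t^{-2/3}$.

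\begin{remark}[What is not proved]
We do not know how to verify \eqref{eq:pole-u} when $p=1$. The value $9/7$ is a product of the method. Openness is in the weighted space $X_m$, not in the energy space, and only within a channel. In view of the transverse instability of line solitons \cite{ZR}, we expect rings to break up under perturbations without symmetry, and we make no claim about generic data of that kind.
\end{remark}

\subsection{The mechanism}

The profile solves
\begin{equation}\label{eq:v}
 i\partial_sv=Lv-g(s)|v|^pv,\qquad g(s)=s^{p-2}=\Lambda^{2-p/2},
\end{equation}
and $t\to\infty$ corresponds to $s\downarrow0$. Away from the pole this is a one dimensional NLS with a growing coupling constant. Its solitons of unit mass have width $\Lambda^{-1}$ and period of order $\Lambda^{-2}$. The coupling changes appreciably in a time $s$, that is, after
\begin{equation}\label{eq:tau}
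 \tau(s)=s\Lambda^2=s^{-(1-2a)}
\end{equation}
periods. We have $\tau\to\infty$ precisely when $p<4/3$, and then a soliton can adjust adiabatically.

In the original variables the binding energy of the ring tends to zero, so the conserved energy cannot keep it together. We use the rescaled energy $\Lambda^{-2}E$ instead. Write
\[
 V=g|v|^p,\qquad K=\|\nabla_\mu v\|^2,\qquad \Pi=\frac1{p+2}\int V|v|^2r\,dr,\qquad E=\frac12K-\Pi,
\]
and $\beta=2(1-a)$, so that $\Lambda^{-2}=s^\beta$. The key identity is
\begin{equation}\label{eq:key}
 \frac d{ds}\bigl(s^\beta E\bigr)=\frac\beta2\,s^{\beta-1}\Bigl(K-\frac p2\Pi\Bigr).
\end{equation}
The last factor is the right hand side of the \emph{one dimensional} virial identity. It vanishes for a soliton and is positive for radiation. If it is nonnegative on average, a negative value of $s^\beta E$ survives as $s\downarrow0$, and this forces concentration.

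The solution may split into any number of moving and colliding lumps, and the errors must be summable over all dyadic times. We therefore apply the virial identity to the squared distance from a finite set of centers. At each instant the centers minimize the variance of the mass plus a price for each center. Minimality makes the variance semiconcave in time. It also keeps the lumps away from the corners of the weight, and this gains a power of $\tau$.

The other danger comes from the pole. A two dimensional soliton of arbitrarily small mass sitting there would eventually dominate $E$, so we must show that the ring never emits enough to create one. We prove $\|Lv\|\lesssim\Lambda^2\tau^2$. When $\tau$ is a small power of $t$, this leaves too little energy in the frequencies that are fast enough to reach the pole.

\subsection{Relation with the literature and organization}

Modified wave operators for the flat quadratic equation go back to Ginibre--Ozawa \cite{GO}. Shen--Wu \cite{SW} recently removed the smallness condition for both signs. The magnetic theory is due to D'Ancona--Ozawa \cite{DO} and Fanelli--Georgiev--Lucente--Visciglia \cite{FGLV}, and relies on the dispersive estimate of \cite{FFFP}. For the flat focusing equation, the threshold of scattering in weighted spaces was studied by Masaki \cite{Mas}.

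Soliton resolution holds for all bounded radial solutions of the energy critical wave equation \cite{DKM,JL}. Chen--Holmer--Shen \cite{CHS1} disproved its fixed profile version for that equation without symmetry, and report a similar example for NLS in \cite{CHS2}. There a localized core persists, and specially prepared radiation keeps changing its shape. Here no core persists, and the data fill an open set. We know of no earlier open set of counterexamples for a pure power NLS.

Rings with a one dimensional soliton profile are known in blowup theory for mass supercritical powers. Collapsing rings were predicted by Fibich--Gavish--Wang \cite{FGW} and constructed by Merle--Rapha\"el--Szeftel \cite{MRS} and Holmer--Perelman--Roudenko \cite{HPR}, by integrating backwards from the singularity; \cite{MRS} poses their radial stability as an open problem. Rapha\"el \cite{Rap} and Rapha\"el--Szeftel \cite{RS} proved the stability of standing rings for the quintic equation. Our plan of separating one dimensional dynamics on the ring from small data dynamics at the origin is the same as theirs. The clustering functional of Section~\ref{sec:virial} is a continuum analogue of Graf's construction for the $N$-body problem \cite{Graf}. The modified energy of Section~\ref{sec:pole} is a localized form of those in \cite{OV,PTV}.

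Section~\ref{sec:prelim} contains the preliminaries. Section~\ref{sec:virial} proves the almost monotonicity of $s^\beta E$, and Section~\ref{sec:pole} excludes concentration at the pole. The main results are derived in Section~\ref{sec:proofs}.

\section{Preliminaries and global theory}\label{sec:prelim}

We use the real scalar product $\langle f,h\rangle=\operatorname{Re}\int f\overline h\,r\,dr$. Recall that $\|L^{1/2}f\|=\|\nabla_\mu f\|$. We put $N(z)=|z|^pz$ and regard $N$ as a map of $\R^2$. Its differential $N'(z)$ is symmetric and nonnegative, with $|N'(z)|\le C|z|^p$. If $p>1$, then $N\in C^2$ and $|N''(z)|\le C|z|^{p-1}$.

\subsection{Pointwise bounds}

\begin{lemma}[Sobolev inequalities]
For $f\in\dom(L)$ and every bounded interval $W\subset[1/4,\infty)$,
\begin{align}
 r|f(r)|^2&\le2\|f\|\,\|f_r\|,\label{eq:radial}\\
 \sup_W|f|^2&\le C\bigl(|W|^{-1}\|f\|_W^2+\|f\|_W\|f_r\|_W\bigr),\label{eq:local}\\
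 \|f\|_\infty&\le C\bigl(1+\|f\|+\|\nabla_\mu f\|\bigr)\log^{1/2}\bigl(2+\|Lf\|\bigr).\label{eq:BG}
\end{align}
\end{lemma}

\begin{proof}
The first two follow by integrating $\partial_r|f|^2$. The third is the Brezis--Gallou\"et inequality \cite{BG} for $L$. The Hankel transform $\hat f$ of order $\mu$ is unitary and turns $L$ into multiplication by $k^2$. Since $|J_\mu|\le1$, we have $\|f\|_\infty\le\int|\hat f(k)|k\,dk$. Split this integral at $k=2+\|Lf\|$ and apply Cauchy--Schwarz, with weights $1+k$ and $k^2$ respectively.
\end{proof}

In particular $\dom(L)$ embeds continuously in $L^\infty$.

\subsection{The pseudoconformal reduction}\label{sec:pc}

By the Hankel factorization of $e^{-itL}$ \cite[Lemma A.1]{DO}, formula \eqref{eq:profile} maps the solutions of $i\partial_sv=Lv$ onto those of $i\partial_tu=H_\alpha u$ in the channel. At fixed time it is an isometry up to a constant. Since $|u|^p=s^2V$ and $|dt|=s^{-2}|ds|$, it also maps the Duhamel formula for \eqref{eq:v} to that for \eqref{eq:NLS}.

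For $e^{im\theta}f\in X_m$, integration by parts with truncated weights gives $\|r\nabla_\mu f\|^2=\langle Lf,r^2f\rangle+2\|f\|^2$. Moreover
\[
 L(e^{ibr^2}f)=e^{ibr^2}\bigl(Lf-4ibrf_r-4ibf+4b^2r^2f\bigr)\qquad(b\in\R).
\]
Hence $u(t_0)\mapsto e^{im\theta}v_0$ is a homeomorphism of $X_m$. The quantities in \eqref{eq:O} are continuous on $\dom(L)$, so $\mathcal O(A,t_0)$ is open.

\subsection{Global solutions and identities}

\begin{proposition}[Global theory]\label{prop:global}
Let $1\le p<2$, $s_0>0$ and $v_0\in\dom(L)$. Equation \eqref{eq:v} has a unique solution
\[
 v\in C((0,\infty);\dom(L))\cap C^1((0,\infty);L^2),\qquad v(s_0)=v_0 .
\]
Its norm $\|v\|$ is constant, and
\begin{equation}\label{eq:Eprime}
 sE'=(2-p)\Pi .
\end{equation}
With $\dot v=\partial_sv$,
\begin{equation}\label{eq:vdot}
 \frac12\frac d{ds}\|\dot v\|^2=-\langle gN'(v)\dot v+g'N(v),\,i\dot v\rangle .
\end{equation}
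\end{proposition}

\begin{proof}
We recall Kato's argument \cite{Kato}. Put $\mathcal N=gN(v)$. Differentiating Duhamel's formula gives
\[
 \dot v(s)=-ie^{-i(s-s_0)L}\bigl(Lv_0-\mathcal N(s_0)\bigr)
 +i\int_{s_0}^se^{-i(s-s')L}\dot{\mathcal N}(s')\,ds',\qquad Lv=i\dot v+\mathcal N .
\]
Since $\dom(L)\subset L^\infty$, on a short interval the Duhamel map preserves a ball of $L^\infty\dom(L)\cap W^{1,\infty}L^2$ and contracts it in $L^\infty L^2$. The same formulas give the stated regularity and \eqref{eq:vdot}. Mass conservation and \eqref{eq:Eprime} follow by pairing the equation with $iv$ and $\dot v$.

On a compact time interval, the Gagliardo--Nirenberg inequality in $\R^2$ gives $\Pi\le CK^{p/2}\le K/4+C$. So $K$ is bounded, by \eqref{eq:Eprime} and Gronwall's lemma. Then $\|Lv\|\le\|\dot v\|+C$, and \eqref{eq:BG} yields $\|v\|_\infty^p\le C\log(2+\|\dot v\|)$. Now \eqref{eq:vdot} shows that $\|\dot v\|$ stays finite.
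\end{proof}

The corresponding $u$ is locally bounded in time with values in $L^2\cap L^\infty$, so it is the $L^2$ solution of \eqref{eq:NLS}. Identity \eqref{eq:key} follows from \eqref{eq:Eprime}, because $2-p-\beta=-\beta p/4$.

We also need the standard mass and virial identities. If $\Psi(r)$ is real, bounded and Lipschitz, then
\begin{equation}\label{eq:flux}
 \frac d{ds}\int\Psi|v|^2r\,dr=2\int\Psi'\operatorname{Im}(\overline vv_r)\,r\,dr,
 \qquad \Bigl|\frac d{ds}\|\Psi v\|\Bigr|\le2\|\Psi'\|_\infty\|v_r\| .
\end{equation}
If moreover $\Psi$ is smooth, has bounded derivatives and vanishes near $0$, then
\begin{equation}\label{eq:virial}
 \frac{d^2}{ds^2}\int\Psi|v|^2r\,dr
 =\int\Bigl[4\Psi''\sigma+\Bigl(\frac{4\mu^2\Psi'}{r^3}-\Delta^2\Psi
 -\frac{2p}{p+2}\frac{\Psi'}rV\Bigr)|v|^2\Bigr]r\,dr,
\end{equation}
where $\Delta=\partial_r^2+r^{-1}\partial_r$ and
\[
 \sigma=|v_r|^2-\frac p{2(p+2)}V|v|^2 .
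\]

\section{The cluster virial inequality}\label{sec:virial}

From now on $1\le p<4/3$, and $v$ is a solution whose datum satisfies \eqref{eq:O}. Constants depend only on $A,p,\mu$, and $s_0$ is small in terms of the same quantities. In particular $\tau\ge\tau_0:=\tau(s_0)$ is large for $s\le s_0$. We fix a smooth $\zeta$ with $0\le\zeta\le1$, $\zeta=0$ for $r\le1/4$ and $\zeta=1$ for $r\ge1/2$.

In this section we assume that, for $s$ in an interval $[s_*,s_0]$,
\begin{equation}\label{eq:pole}
 V(s,r)\le\Lambda^2\tau^{-1/2}\qquad\text{for }r\le1/2 .
\end{equation}
This is \eqref{eq:pole-u} in the new variables.

\begin{lemma}[Upper bounds]\label{lem:upper}
Under \eqref{eq:pole} we have, on $[s_*,s_0]$,
\begin{equation}\label{eq:upper}
 K+\Pi+\|V\|_\infty\le C\Lambda^2,\qquad \|v\|_\infty\le C\Lambda^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:Eprime}, $E(s)\le E(s_0)<0$. Using \eqref{eq:pole} for $r\le1/2$ and \eqref{eq:radial} for $r\ge1/2$,
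\[
 K\le2\Pi\le C\|V\|_\infty\le C\Lambda^2+C\Lambda^{2-p/2}K^{p/4}.
\]
Since $p<4$, this gives \eqref{eq:upper}.
\end{proof}

\subsection{Optimal centers}

Let $w>0$, $0<\varepsilon\le1/4$ and $h=\varepsilon^2w$. Let $\kappa_h=h^{-1}\kappa(\cdot/h)$, where $\kappa\ge0$ is smooth, supported in $[-1,1]$ and of integral one. For a finite, possibly empty, set $Z\subset\R$ put
\[
 \varphi_Z(x)=\tfrac12\min\{\dist(x,Z),w\}^2,\qquad \Phi_Z=\varphi_Z*\kappa_h .
\]
The function $\varphi_Z$ is $w$-Lipschitz, so uniformly in $Z$
\begin{equation}\label{eq:Phi-bounds}
 0\le\Phi_Z\le w^2/2,\qquad |\Phi_Z^{(j)}|\le C_j\,wh^{1-j}\quad(j\ge1).
\end{equation}
For $0\le\rho\in L^1(\R)$ define
\begin{equation}\label{eq:G}
 \mathcal G(\rho)=\inf_Z\Bigl\{\int\Phi_Z\,\rho\,dx+\varepsilon w^2\,\#Z\Bigr\}.
\end{equation}

\begin{lemma}[Optimal centers]\label{lem:centers}
Let $\int\rho\le M$. Then $0\le\mathcal G(\rho)\le Mw^2/2$, and the infimum is attained. For a minimizer $Z$, the function $\omega=1-\Phi_Z''$ satisfies
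\begin{equation}\label{eq:omega}
 \omega\ge0,\qquad \int\omega\rho\le M,\qquad
 \int_x^{x+h}\rho\le(4+25M^2)\,\varepsilon\quad\text{whenever }\omega(x)>0 .
\end{equation}
\end{lemma}

\begin{proof}
The upper bound comes from $Z=\emptyset$. A minimizing sequence has bounded cardinality. Along a subsequence each of its points converges or escapes to infinity, and by dominated convergence the set of finite limits is a minimizer.

We have $\varphi_Z''=1-\nu$, where $\nu$ is a nonnegative measure. It is carried by the set $\{\dist(\cdot,Z)\ge w\}$ and by the midpoints of consecutive centers at distance $D\le2w$. At such a midpoint it has an atom of mass $D$. Thus $\omega=\nu*\kappa_h\ge0$. We compare $Z$ with three kinds of competitors.

\emph{Adding a center.} Suppose $\dist(x_0,Z)\ge w$. Adding $x_0$ does not increase $\varphi_Z$ anywhere. For $|x-x_0|\le4h$ it lowers $\varphi_Z$ by at least $\frac12(w-4h)^2-8h^2\ge w^2/4$, since $h\le w/16$. So it lowers $\Phi_Z$ by at least $w^2/4$ for $|x-x_0|\le3h$. By minimality,
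\begin{equation}\label{eq:dust}
 \int_{|x-x_0|\le3h}\rho\le4\varepsilon .
\end{equation}

\emph{Removing a center.} If two centers are at distance $D$, removing one of them raises $\dist(\cdot,Z)$ by at most $D$, and $\Phi_Z$ by at most $wD$. Hence $\varepsilon w^2\le wDM$, that is,
\begin{equation}\label{eq:separation}
 D\ge\varepsilon w/M .
\end{equation}

\emph{Translating all centers.} For $b>0$ let $T_b(x)=(b-|x|)_+$. Then
\[
 \Phi_Z(x+b)+\Phi_Z(x-b)-2\Phi_Z(x)=(T_b*\Phi_Z'')(x)=b^2-(T_b*\omega)(x).
\]
Comparing $Z$ with $Z\pm b$, we see that the integral of this expression against $\rho$ is nonnegative. Therefore
\begin{equation}\label{eq:translation}
 \int(T_b*\omega)\rho\le b^2M .
\end{equation}
Dividing by $b^2$ and letting $b\to0$ gives $\int\omega\rho\le M$. Now take $b=5h$, and let $x_0$ be a midpoint carrying an atom $D$. Then $T_b*\omega\ge Dh$ for $|x-x_0|\le3h$. By \eqref{eq:translation} and \eqref{eq:separation},
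\begin{equation}\label{eq:corner}
 \int_{|x-x_0|\le3h}\rho\le\frac{25hM}D\le25M^2\varepsilon .
\end{equation}

If $\omega(x)>0$, then $x$ is within $h$ of a point $x_0$ to which \eqref{eq:dust} or \eqref{eq:corner} applies. This completes the proof of \eqref{eq:omega}.
\end{proof}

\subsection{Almost monotonicity}

\begin{proposition}[Rescaled energy]\label{prop:monotone}
Under \eqref{eq:pole},
\begin{equation}\label{eq:monotone}
 s^\beta E(s)\le s_0^\beta E(s_0)+C\tau_0^{-1/32}\qquad(s_*\le s\le s_0).
\end{equation}
\end{proposition}

\begin{proof}
It suffices to prove that
\begin{equation}\label{eq:dyadic}
 \int_{s''}^{s'}s^{\beta-1}\Bigl(K-\frac p2\Pi\Bigr)ds\ge-C\tau(s')^{-1/32}
\end{equation}
whenever $[s'',s']\subset[s_*,s_0]$ and $s''\ge s'/2$. Indeed $\tau$ is a negative power of $s$, so these errors can be summed over dyadic intervals, and \eqref{eq:key} then gives \eqref{eq:monotone}.

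In the rest of the proof $\Lambda$ and $\tau$ are evaluated at $s'$; their values on $[s'',s']$ are comparable. Choose
\[
 w=(s')^{1/2}=\Lambda^{-1}\tau^{1/2},\qquad \varepsilon=\tau^{-1/8},\qquad
 h=\varepsilon^2w=\Lambda^{-1}\tau^{1/4}.
\]
Let $\rho_s(r)=\zeta(r)|v(s,r)|^2r$, extended by zero to $\R$, and put
\[
 I_Z(s)=\int\Phi_Z\,\rho_s\,dr,\qquad G(s)=\mathcal G(\rho_s).
\]
The function $G$ is continuous, since $\mathcal G$ is Lipschitz on $L^1$, and $0\le G\le Cs'$.

Apply \eqref{eq:virial} with $\Psi=\zeta\Phi_Z$. By \eqref{eq:Phi-bounds} we have $\Psi'=O(w)$, $\Psi''=\zeta\Phi_Z''+O(w)$ and $\Delta^2\Psi=O(wh^{-3})$. Here $w\le\tau^{-1/2}$ and $wh^{-3}=\Lambda^2\tau^{-1/4}$. With \eqref{eq:upper}, we find that $I_Z\in C^2$ and
\begin{equation}\label{eq:IZ}
 I_Z''=4\int\zeta\,\Phi_Z''\,\sigma\,r\,dr+O(\Lambda^2\tau^{-1/4}),
\end{equation}
uniformly in $Z$.

Fix $s$, let $Z$ be a minimizer for $\rho_s$, and write $\Phi_Z''=1-\omega$. By \eqref{eq:pole},
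\[
 \int\zeta\sigma\,r\,dr\le K-\frac p2\Pi+C\Lambda^2\tau^{-1/2}.
\]
Suppose $\omega(r)>0$ and $r\ge1/2$. Then $\|v\|_{[r,r+h]}^2\le C\varepsilon$ by \eqref{eq:omega}. Since $h^{-1}\le\Lambda$, inequality \eqref{eq:local} gives $|v(r)|^2\le C\varepsilon^{1/2}\Lambda$. Therefore
\[
 V(r)\le C\Lambda^2\varepsilon^{p/4}\le C\Lambda^2\tau^{-1/32}.
\]
For $r\le1/2$ the last bound follows from \eqref{eq:pole}. Dropping the gradient term, which has a favorable sign, we get
\[
 -\int\zeta\omega\sigma\,r\,dr\le C\int\omega V\rho_s\,dr
 \le C\Lambda^2\tau^{-1/32}\int\omega\rho_s\,dr\le C\Lambda^2\tau^{-1/32}.
\]
Thus \eqref{eq:IZ} yields, at the time $s$ for which $Z$ is optimal,
\[
 I_Z''(s)\le B(s):=4\Bigl(K-\frac p2\Pi\Bigr)(s)+C\Lambda^2\tau^{-1/32}.
\]

The function $I_Z+\varepsilon w^2\#Z$ lies above $G$ and touches it at $s$. Let $\widetilde B$ be a second primitive of the continuous function $B$. It follows that, for $\delta>0$, no function $G-\widetilde B-\delta s^2-(\text{affine})$ has an interior local minimum. So $G-\widetilde B$ is concave, that is,
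\begin{equation}\label{eq:semiconcave}
 G''\le B\quad\text{in }\mathcal D'((s'',s')).
\end{equation}

Put $\ell=s'\tau^{-1/2}$. By \eqref{eq:upper}, an interval of length $O(\ell)$ contributes $O(\tau^{-1/2})$ to the integral in \eqref{eq:dyadic}. So we may assume $s'-s''>2\ell$. Choose $\psi\in C_c^\infty((s'',s'))$ with $0\le\psi\le1$ and $|\psi^{(j)}|\le C\ell^{-j}$ for $j=1,2$, equal to one at distance more than $\ell$ from the endpoints. Testing \eqref{eq:semiconcave} with $\psi s^{\beta-1}$ gives
\[
 \int\psi s^{\beta-1}B\,ds\ge\int(\psi s^{\beta-1})''G\,ds
 \ge-C\frac{(s')^{\beta}}\ell=-C\tau^{-1/2}.
\]
Since $(s')^\beta\Lambda^2=1$, this proves \eqref{eq:dyadic}.
\end{proof}

\section{No concentration at the pole}\label{sec:pole}

In this section $9/7\le p<4/3$. For $s\le1$ we then have
\begin{equation}\label{eq:range}
 \tau\le s^{-1/19},\qquad s\Lambda=s^a\le s^{9/19}.
\end{equation}

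\begin{proposition}[Bound near the pole]\label{prop:pole}
For all $0<s\le s_0$,
\begin{equation}\label{eq:boot}
 \sup_{r\le1/2}|v(s,r)|\le s^{-0.21}.
\end{equation}
\end{proposition}

Since $0.79\,p>1.01$, the bound \eqref{eq:boot} implies
\begin{equation}\label{eq:Vin}
 V\le s^{-0.99}\qquad\text{for }r\le1/2 .
\end{equation}
This is stronger than \eqref{eq:pole}, because $\Lambda^2\tau^{-1/2}=s^{-1}\tau^{1/2}$.

We argue by continuity. Applying \eqref{eq:BG} to $v_0$ times a fixed cutoff supported in $r<1$, and using \eqref{eq:O}, we get $|v_0|\le C\log^{1/2}(1/s_0)$ for $r\le1/2$. So \eqref{eq:boot} holds strictly at $s_0$. \emph{We now assume \eqref{eq:boot} on an interval $[s_*,s_0]$, and show that it holds there with an extra factor $1/2$.} Lemma~\ref{lem:upper} is available on this interval.

\subsection{Growth of the graph norm}

\begin{lemma}[Second order bound]\label{lem:H2}
On $[s_*,s_0]$,
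\begin{equation}\label{eq:H2}
 \|Lv\|+\|v_{rr}\|_{(1/4,\infty)}\le C\Lambda^2\tau^2 .
\end{equation}
\end{lemma}

\begin{proof}
Define
\[
 \mathcal C=\frac12\langle\zeta N'(v)v_r,v_r\rangle,\qquad
 \mathcal F=\frac12\|\dot v\|^2+g\,\mathcal C+\Lambda^4 .
\]
By \eqref{eq:upper}, $0\le g\,\mathcal C\le C\Lambda^4$. For $r\ge1/4$ the equation reads
\[
 i\dot v=-v_{rr}+e,\qquad e=-\frac{v_r}r+\frac{\mu^2v}{r^2}-Vv,\qquad
 \|e\|_{(1/4,\infty)}\le C\Lambda^2 .
\]
Thus the left hand side of \eqref{eq:H2} is at most $C\mathcal F^{1/2}$. Also $\mathcal F(s_0)\le C\Lambda_0^4$ by \eqref{eq:O}.

In the first term of \eqref{eq:vdot} write $1=(1-\zeta)+\zeta$. Use \eqref{eq:Vin} on the support of $1-\zeta$, and the equation on the support of $\zeta$. Since $|g'|\le Cg/s$ and $1/s\le\Lambda^2$, we obtain
\begin{equation}\label{eq:first}
 \frac12\frac d{ds}\|\dot v\|^2=g\langle\zeta N'(v)\dot v,v_{rr}\rangle
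 +O\bigl(s^{-0.99}\|\dot v\|^2+\Lambda^4\|\dot v\|\bigr).
\end{equation}
On the other hand, one integration by parts gives
\begin{equation}\label{eq:second}
\begin{split}
 \mathcal C'={}&-\langle\zeta N'(v)v_{rr},\dot v\rangle
 +\frac12\langle\zeta N''(v)[\dot v,v_r],v_r\rangle\\
 &-\langle\zeta N''(v)[v_r,v_r],\dot v\rangle
 -\langle r^{-1}(r\zeta)'N'(v)v_r,\dot v\rangle .
\end{split}
\end{equation}
To justify this, mollify $v$ in time. As $N\in C^2$, the integrated identity passes to the limit in $C(H^2)\cap C^1(L^2)$ on $r>1/4$.

Because $N'(v)$ is symmetric, the first term of \eqref{eq:second}, multiplied by $g$, cancels the first term of \eqref{eq:first}. For the other terms we use
\[
 g\|v\|_\infty^{p-1}\le C\Lambda^{3/2},\qquad
 \sup_{r\ge1/4}|v_r|^2\le C\|v_r\|\,\|v_{rr}\|_{(1/4,\infty)}\le C\Lambda\mathcal F^{1/2}.
\]
After multiplication by $g$, the two terms containing $N''$ are then bounded by
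\[
 C\Lambda^{3/2}\cdot\Lambda^{1/2}\mathcal F^{1/4}\cdot\Lambda\cdot\mathcal F^{1/2}
 =C\Lambda^3\mathcal F^{3/4},
\]
and the last term by $C\Lambda^3\mathcal F^{1/2}$. Finally $|g'|\,\mathcal C+|(\Lambda^4)'|\le C\Lambda^6$. Since $\Lambda\le\mathcal F^{1/4}$, we conclude that
\[
 |\mathcal F'|\le C\Lambda^3\mathcal F^{3/4}+Cs^{-0.99}\mathcal F .
\]
The coefficient $s^{-0.99}$ is integrable, so Gronwall's lemma gives
\[
 \mathcal F(s)^{1/4}\le C\Lambda_0+C\int_s^{s_0}\Lambda^3\le Cs\Lambda^3=C\Lambda\tau .
 \qedhere
\]
\end{proof}

\subsection{Propagation of smallness}

Put
\[
 s_k=2^{-k}s_0,\qquad d_k=s_k^{1/25},\qquad R_0=1,\qquad R_{k+1}=R_k-2d_k .
\]
For $s_0$ small, $R_k\ge3/4$ for all $k$. We prove by induction that
\begin{equation}\label{eq:induction}
 \|\nabla_\mu v(s_k)\|_{(0,R_k)}\le s_k^{-1/5}
\end{equation}
as long as $s_k\ge s_*$. For $k=0$ this follows from \eqref{eq:O}. Assume \eqref{eq:induction} for some $k$, and let $s\in[s_{k+1},s_k]\cap[s_*,s_0]$. The constants below do not depend on $k$.

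\emph{Step 1: the potential is small for $r\le R_k-d_k$.}
By \eqref{eq:local} and \eqref{eq:induction}, $|v(s_k)|^2\le Cs_k^{-1/5}$ on $[1/4,R_k]$. Let $r_0\in[1/2,R_k-d_k]$, $\ell=s_k^{0.38}$ and $W=[r_0-\ell,r_0+\ell]$. Apply \eqref{eq:flux} with a cutoff which equals one on $W$ and is supported in the doubled interval. The doubled interval lies in $[1/4,R_k]$. By \eqref{eq:upper} and \eqref{eq:range},
\[
 \|v(s)\|_W\le C\ell^{1/2}s_k^{-1/10}+C\ell^{-1}s_k^{9/19}\le Cs_k^{0.09}.
\]
Since $\ell^{-1}\le\Lambda$, inequality \eqref{eq:local} gives $|v(s,r_0)|^2\le Cs^{0.09}\Lambda$. Hence
\[
 V(s,r_0)\le C\Lambda^2s^{0.045p}=Cs^{-1}\tau\,s^{0.045p}.
\]
Now $0.045\cdot\frac97-\frac1{19}>0.005$. Together with \eqref{eq:Vin}, this proves
\begin{equation}\label{eq:Vsmall}
 V(s,r)\le Cs^{-0.995}\qquad\text{for }r\le R_k-d_k .
\end{equation}

\emph{Step 2: the localized energy estimate.}
Let $0\le\chi\le1$ be smooth, with $\chi=1$ for $r\le R_{k+1}$, $\chi=0$ for $r\ge R_k-d_k$, and $|\chi^{(j)}|\le C_jd_k^{-j}$. The function $\tilde v=\chi v$ solves
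\[
 i\partial_s\tilde v=L\tilde v-g\chi N(v)+S,\qquad S=2\chi'v_r+(\Delta\chi)v .
\]
Both $\chi N(v)$ and $S$ belong to the form domain of $L$. The chain rule gives
\[
 |\nabla_\mu(g\chi N(v))|\le CV\bigl(|\nabla_\mu\tilde v|+|\chi'||v|\bigr),
\]
and the left hand side vanishes for $r\ge R_k-d_k$. Since $d_k^{-1}\le\Lambda$ and $S$ is supported in $[1/2,1]$, Lemma~\ref{lem:H2} gives
\[
 \|\nabla_\mu S\|\le Cd_k^{-1}\Lambda^2\tau^2 .
\]
Pair the equation with $iL\tilde v$ and use \eqref{eq:Vsmall}. We obtain
\[
 \Bigl|\frac d{ds}\|\nabla_\mu\tilde v\|\Bigr|
 \le Cs^{-0.995}\bigl(\|\nabla_\mu\tilde v\|+d_k^{-1}\bigr)+Cd_k^{-1}\Lambda^2\tau^2 .
\]
At time $s_k$ we have $\|\nabla_\mu\tilde v\|\le s_k^{-1/5}+Cd_k^{-1}$. Gronwall's lemma yields
\[
 \|\nabla_\mu\tilde v(s)\|\le\exp\bigl(Cs_k^{0.005}\bigr)
 \bigl(s_k^{-1/5}+Cd_k^{-1}\tau(s_k)^3\bigr).
\]
By \eqref{eq:range}, $d_k^{-1}\tau(s_k)^3\le s_k^{-1/25-3/19}$, and $\frac1{25}+\frac3{19}<\frac15$. So for $s_0$ small,
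\begin{equation}\label{eq:closed}
 \|\nabla_\mu\tilde v(s)\|\le2^{1/5}s_k^{-1/5}=s_{k+1}^{-1/5}.
\end{equation}
This closes the induction.

\emph{Step 3: conclusion.}
By Lemma~\ref{lem:H2}, $\|L\tilde v\|\le\|Lv\|+\|S\|\le Cs^{-2}$. From \eqref{eq:BG} and \eqref{eq:closed} we get
\[
 \sup_{r\le1/2}|v(s,r)|\le\|\tilde v(s)\|_\infty
 \le Cs^{-1/5}\log^{1/2}(1/s)\le\tfrac12s^{-0.21}
\]
on all of $[s_*,s_0]$. The left hand side is continuous in $s$, so \eqref{eq:boot} holds on $(0,s_0]$. Proposition~\ref{prop:pole} is proved. \qed

\section{Rings, failure of resolution, and orbital stability}\label{sec:proofs}

\subsection{Formation of a ring}

\begin{proof}[Proof of Theorems~\ref{the:main} and~\ref{the:conditional}]
In both cases \eqref{eq:pole} holds on $(0,s_0]$, by Proposition~\ref{prop:pole} or by hypothesis. For $s_0$ small, Proposition~\ref{prop:monotone} and \eqref{eq:O} give
\[
 \Pi(s)\ge-E(s)\ge\frac{\Lambda^2}{2A}\qquad(0<s\le s_0).
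\]
As $\Pi\le A^2\|V\|_\infty$, we find $\|V\|_\infty\ge C^{-1}\Lambda^2$. With \eqref{eq:upper}, this says that $\|v\|_\infty$ is comparable to $\Lambda^{1/2}$. Since $\|u\|_\infty=s\|v\|_\infty$ and $s\Lambda^{1/2}=t^{-2/(4-p)}$, we have proved (i).

Choose $r(s)$ with $|v(s,r(s))|^2\ge C^{-1}\Lambda$. Then $r(s)\ge1/2$ by \eqref{eq:pole}, since $\tau$ is large, and $r(s)\le C$ by \eqref{eq:radial}. On $W=[r(s),r(s)+\Lambda^{-1}]$, inequality \eqref{eq:local} gives
\[
 C^{-1}\Lambda\le C\Lambda\bigl(\|v\|_W^2+\|v\|_W\bigr).
\]
So $\|v\|_W$ is bounded below. This is (ii) with $R(t)=t\,r(1/t)$, because $t\Lambda^{-1}=t^a$.

Finally, $\Lambda$ is integrable at $s=0$. By \eqref{eq:flux}, the integral $\int\Psi|v(s)|^2r\,dr$ therefore has a limit for every bounded Lipschitz $\Psi$. Applying \eqref{eq:flux} to slowly varying cutoffs at infinity shows that the measures $|v(s)|^2r\,dr$ are tight. Hence they converge weakly on $[0,\infty)$. Let $c$ be a limit point of $r(s)$ as $s\downarrow0$. By (ii), the limit measure gives mass at least $C^{-1}$ to every closed interval centered at $c$, and so to $\{c\}$. Since $t^2|u(t,ty)|^2=|v(s,|y|)|^2$, this proves (iii).
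\end{proof}

\subsection{Failure of resolution}

\begin{proof}[Proof of Corollary~\ref{cor:failure}]
Take $A$ and $t_0\ge T$ such that $\mathcal O(A,t_0)$ contains a datum \eqref{eq:example} with $f=0$. The equation is invariant under time translations and under the scaling $u\mapsto\lambda^{2/p}u(\lambda^2t,\lambda x)$. Let $\mathcal U$ be the union over $\lambda>0$ of the rescaled copies of $\mathcal O(A,t_0)$. It is open. The scaling multiplies $\|u\|_2$, $\|H_\alpha^{1/2}u\|_2$ and $\|u\|_\infty$ by positive powers of $\lambda$, which proves the last assertion of the corollary.

Let $u(0)\in\mathcal U$. By Theorem~\ref{the:main}, $\|u(t)\|_\infty\to0$, and there are annuli $S_t$ of area $O(t^{1+a})$ with $\|u(t)\|_{L^2(S_t)}\ge c_0>0$. Put
\[
 U(t)=\mathbf 1_{S_t}u(t)/\|u(t)\|_{L^2(S_t)} .
\]
Then $\|U\|_2=1$, $\|U\|_\infty\to0$ and $\int u\overline U\ge c_0$. The set $S_t/t$ has area $O(t^{a-1})\to0$, so
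\[
 \int t^{-1}|\phi(x/t)|\,|U|\,dx\le\|\phi\|_{L^2(S_t/t)}\longrightarrow0 .
\]
Approximating $\varphi_j$ in $L^2$ by integrable functions, we also get
\[
 \sup_{x_j\in\R^2}\int|\varphi_j(x-x_j)|\,|U|\,dx\longrightarrow0 .
\]
Pairing the function in \eqref{eq:failure} with $U(t)$ gives the result.
\end{proof}

\subsection{Orbital stability}\label{sec:orbital}

We use the following result of Cazenave--Lions \cite{CL}, valid for $0<p<4$. The function $Q$ minimizes $\mathcal E$ among functions of the same $L^2(\R)$ norm, and $\mathcal E(Q)<0$. If $\|F_n\|_{L^2}\to\|Q\|_{L^2}$ and $\limsup\mathcal E(F_n)\le\mathcal E(Q)$, then
\begin{equation}\label{eq:CL}
 \inf_{\gamma,y_0\in\R}\|F_n-e^{i\gamma}Q(\cdot-y_0)\|_{H^1(\R)}\longrightarrow0 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{the:orbital}]
Fix $A$ large in terms of $Q$. For $\delta>0$, let $\mathcal O_\delta(t_0)$ be the subset of $\mathcal O(A,t_0)$ defined by
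\[
 \bigl\|v_0-\Lambda_0^{1/2}Q(\Lambda_0(r-2))\bigr\|<\delta,\qquad
 \Lambda_0^{-2}E(s_0)<2\mathcal E(Q)+\delta .
\]
It is open. For large $t_0$ it contains the data \eqref{eq:example} with $f=0$ and $F$ close to $Q$ in $H^2$. We claim that it has the required property when $\delta$ is small and $t_0$ is large.

Otherwise there are sequences $\delta\to0$ and $s_0\to0$, solutions $v$ with data in $\mathcal O_\delta(t_0)$, and times $s\le s_0$ at which \eqref{eq:orbital} fails for all admissible $\gamma$ and $R$. We omit the index of the sequence. Put $\ell=s_0^{a/2}$, so that $\ell\to0$ and $\ell\Lambda\ge\ell\Lambda_0\to\infty$. The mass of $v_0$ in $|r-2|\ge\ell/2$ tends to zero. By \eqref{eq:flux} and \eqref{eq:upper},
\begin{equation}\label{eq:tails}
 \|v(s)\|_{\{|r-2|\ge\ell\}}\le o(1)+Cs_0^a/\ell\longrightarrow0 .
\end{equation}

Let $0\le\chi\le1$ equal one for $|r-2|\le\ell$ and vanish for $|r-2|\ge2\ell$, with $|\chi'|\le C/\ell$. Define
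\[
 F(y)=\Lambda^{-1/2}(\chi v)(s,2+y/\Lambda).
\]
On the support of $\chi$ the weight $r$ tends to $2$. Hence $\|F\|_{L^2}\to\|Q\|_{L^2}$, by \eqref{eq:tails} and conservation of mass. Since $\ell\Lambda\to\infty$,
\[
 2\int|F'|^2\le\Lambda^{-2}K+o(1).
\]
Since $\|V\|_\infty\le C\Lambda^2$, the bound \eqref{eq:tails} also gives
\[
 \frac2{p+2}\int|F|^{p+2}=\Lambda^{-2}\Pi+o(1).
\]
By Proposition~\ref{prop:monotone}, therefore,
\[
 2\mathcal E(F)\le\Lambda^{-2}E(s)+o(1)\le2\mathcal E(Q)+o(1).
\]
So \eqref{eq:CL} provides $\gamma$ and $y_0$ with $\|F-e^{i\gamma}Q(\cdot-y_0)\|_{H^1}\to0$. As $F$ is supported in $|y|\le2\ell\Lambda$, we have $y_0/\Lambda\to0$. From \eqref{eq:tails} and the exponential decay of $Q$,
\[
 \bigl\|v(s)-e^{i\gamma}\Lambda^{1/2}Q\bigl(\Lambda(r-2)-y_0\bigr)\bigr\|\longrightarrow0 .
\]
By \eqref{eq:profile}, this gives \eqref{eq:orbital} with phase $-\gamma$ and $R=t(2+y_0/\Lambda)$ far enough along the sequence, a contradiction.
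\end{proof}

\end{document}
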